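\documentclass{article}
\usepackage{amsthm,amsmath,amsfonts,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newcommand{\Q}{\mathbf Q}
\newcommand{\Z}{\mathbf Z}
\newcommand{\R}{\mathbf R}
\newcommand{\F}{\mathbf F}
\newcommand{\A}{\mathbf A}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\disc}{\operatorname{disc}}
\newcommand{\Sel}{\operatorname{Sel}}
\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\cS}{\mathcal S}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\begin{document}
\title{\huge The Frequency of Small Lambda Invariants}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove the first case of the Ellenberg--Jain--Venkatesh heuristics in which the action of the cyclotomic Galois group is visible. For $p=3$, the average number of surjections from the Iwasawa module of an imaginary quadratic field onto $\F_3[T]/(T^2)$ is 1, once the trivial zero is removed. We deduce that $\lambda=1$ for at least a quarter of the fields in which 3 does not split, and that $\lambda=2$ for at least a quarter of those in which it does. The predicted proportion in both cases is $0.280\ldots$. The proof counts Kummer generators in cubic fields, using the equidistribution of orbits of $\SL_3$ in $\mathrm{Spin}(5,3)$.
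\end{abstract}

Consider an imaginary quadratic field $F=\Q(\sqrt{-d})$, and write $\lambda$ for the lambda invariant of its cyclotomic $\Z_3$-extension. Hubbard and Washington \cite{HW} study the condition $\lambda\ge2$. They express it as a congruence involving the fundamental unit of $\Q(\sqrt{3d})$, and when 3 splits in $F$ they construct the Kummer generators that account for it. Our question is how often it holds.

Put $\lambda'=\lambda-1$ if 3 splits in $F$, and $\lambda'=\lambda$ otherwise. The random matrix model of Ellenberg, Jain and Venkatesh \cite{EJV} predicts that $\lambda'=j$ with probability
$$
3^{-j}\prod_{i>j}(1-3^{-i}).
$$
This is $0.560\ldots$ for $j=0$ and $0.280\ldots$ for $j=1$. Related heuristics appear in \cite{KrW,KuW,JKLW}. The theorem of Davenport and Heilbronn, with local conditions \cite{NH,BST}, shows that $\lambda'=0$ at least half of the time. As far as we know, no other value of $\lambda'$ has been shown to occur with positive density, for 3 or for any other odd prime.

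There are infinite families with $\lambda\ge2$ \cite{sands}, and there are lower bounds such as $X^{9/10-\epsilon}$ for the number of $d\le X$ with class number divisible by 3 \cite{HB}. Pagano has recently announced that $|\mathrm{Cl}(F)[3]|^2$ is bounded on average (see \cite[Remark 7.1]{tame}), which would give $\lambda'\ge1$ a positive lower density. However, the 3-rank of the class group cannot separate $\lambda'=1$ from $\lambda'\ge2$. For this one has to go up the tower.

In Section 1 we state that the model gives the correct moment for each $\F_3[[T]]$-module of order at most 9. We deduce that $\lambda'=1$ has lower density at least $1/4$. In particular, each of $\lambda=0,1,2$ occurs for a positive proportion of imaginary quadratic fields. In Section 2 we reduce the moments to an equidistribution theorem for the 3-Selmer groups of cubic fields, which is proved in Sections 3 to 7. Section 8 returns to the congruences of \cite{HW} and says what remains open.

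Here is the idea. Following Bhargava, Hanke and Shankar \cite{BHS}, who studied 2-torsion, we mark in each cubic field an integer of index $n$. Its Selmer elements then become $\SL_3$-orbits of isotropic planes in a lattice of $3\times3$ matrices of level $n$. To reach almost all cubic fields of discriminant near $X$, we must take $n$ at least as large as $X^{1/4}$, and there the usual lattice point count has no main term. But the lattices of all levels are isometric, and the corresponding orbits of $\SL_3$ equidistribute in a fixed quotient of $\mathrm{Spin}(5,3)$, by a theorem of Einsiedler, Margulis, Mohammadi and Venkatesh \cite{EMMV}. The cusp of this quotient corresponds to unusually small Kummer generators, which we count directly. The constant is a product of local masses, as in \cite{BS}.

\section{The Iwasawa module}

We discard $F=\Q(\sqrt{-3})$. Let $\chi$ be the character of $F$, let $\Q_\infty$ be the $\Z_3$-extension of $\Q$, and let $1+T$ be a generator of its Galois group $\Gamma$. Let $\mathcal X$ be the Galois group of the largest unramified abelian pro-3 extension of $F\Q_\infty$ in which the primes above 3 split completely.

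\begin{lemma}\label{free} $\mathcal X\simeq\Z_3^{\lambda'}$.
\end{lemma}
\begin{proof}
Let $A_n$ be the 3-class group at level $n$. Then $A_\infty=\varprojlim A_n\simeq\Z_3^\lambda$ by \cite[Corollary 13.29]{washington}, and complex conjugation acts on it by $-1$. We have $\mathcal X=A_\infty/\Z_3x$, where $x=(\mathfrak p_n)$ is a compatible system of primes above 3. If 3 does not split, conjugation fixes $x$, so $x=0$.

Suppose that 3 splits. At each level the minus part of the units has order prime to 3. Hence $\mathfrak p_n$ has order at least $3^n$, and $A_n^\Gamma$ is generated by $\mathfrak p_n$ and the image of $A_0$ (cf. \cite[Section 9]{HW}). Each norm map multiplies the image of $A_0$ by 3, so $A_\infty^\Gamma=\Z_3x\ne0$. Finally, $A_\infty/A_\infty^\Gamma\simeq TA_\infty$ is torsion-free.
\end{proof}

By a \emph{family} we mean the set of all imaginary quadratic fields with prescribed completions at finitely many primes. Fields are always ordered by absolute discriminant.

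\begin{theorem}\label{moments} In every family, the average number of surjections of $\Z_3[[T]]$-modules from $\mathcal X$ onto each of
$$
\F_3,\qquad \F_3\oplus\F_3,\qquad \F_3[T]/(T^2)
$$
is equal to 1.
\end{theorem}

These are the predicted values. In the model, $1+T$ is a random element of $\mathrm{GL}_N(\Z_3)$, and this group is transitive on the surjections from $\F_3^N$ to a given vector space, so every such moment is 1. The first average is the Davenport--Heilbronn theorem. The third is the one that involves $\Gamma$.

\begin{theorem}\label{densities} In every family:\newline
(a) the lower and upper densities of $\lambda'=0$ lie between $1/2$ and $9/16$;\newline
(b) the lower density of $\lambda'=1$ is at least $1/4$;\newline
(c) the upper density of $\lambda'\ge2$ is at most $3/16$.
\end{theorem}
\begin{proof}
Let $r=|\mathcal X/(3,T)\mathcal X|$. The three numbers of surjections are $s_1=r-1$, $s_2=(r-1)(r-3)$, and a number $s_3\ge0$. By Lemma~\ref{free}, $\lambda'=0$ exactly when $r=1$. If $r=3$, then $s_3=0$ when $\lambda'=1$ and $s_3=6$ when $\lambda'\ge2$. If $r\ge9$, then $\lambda'\ge2$. Checking these cases gives
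\begin{gather*}
1-\frac{s_1}2\le\mathbf 1_{\lambda'=0}\le1-\frac{s_1}2+\frac{s_2}{16},\\
\mathbf 1_{\lambda'=1}\ge\frac{s_1}2-\frac{s_2}{12}-\frac{s_3}6,\qquad
\mathbf 1_{\lambda'\ge2}\le\frac{s_2}{48}+\frac{s_3}6.
\end{gather*}
Now take averages.
\end{proof}

\section{Cubic fields}

For an \'etale cubic algebra $K$ over a field $E$ of characteristic 0, let $M$ be the 3-torsion in the torus of elements of norm 1. It has order 9, and Kummer theory gives
\begin{equation}\label{kummer}
H^1(E,M)=\{(\delta,\nu)\in K^\times\times E^\times: N\delta=\nu^3\}\big/\{(\beta^3,N\beta):\beta\in K^\times\}.
\end{equation}
We usually omit $\nu$. There is an exact sequence
$$
1\to\mu_3\to M\to\mu_3\otimes\chi\to1,
$$
where $\chi$ is the character of the quadratic resolvent of $K$. Call a class \emph{rational} if it comes from $H^1(E,\mu_3)$.

Fix a finite set $S$ of primes containing 2 and 3. Fix an \'etale cubic algebra $K_v$ over $\Q_v$ for each $v\in S\cup\{\infty\}$. Let $\mathcal K$ be the set of cubic fields that have these completions and are not totally ramified at any prime outside $S$.

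\begin{theorem}\label{selmer} For $p\in S$, let $\cL_p$ be a subset of $H^1(\Q_p,M)$ stable under $\mathrm{Aut}(K_p)$. For $K\in\mathcal K$, let $s(K)$ be the number of non-rational classes in $H^1(\Q,M)$ that are unramified outside $S$ and lie in $\cL_p$ for all $p\in S$. Then the average of $s(K)$ over $\mathcal K$ is
$$
\mathfrak m=\frac1{|M(\R)|}\prod_{p\in S}\frac{|\cL_p|}{|M(\Q_p)|}.
$$
\end{theorem}

We also need the Davenport--Heilbronn theorem in the form \cite[Theorem 8]{BST}: the number of fields in $\mathcal K$ with $|\disc K|\le X$ is asymptotic to
\begin{equation}\label{DH}
\frac{X}{2|\mathrm{Aut}\,K_\infty|}\prod_{p\in S}\Big(1-\frac1p\Big)\frac{|\disc K_p|_p}{|\mathrm{Aut}\,K_p|}\prod_{p\notin S}\Big(1-\frac1{p^2}\Big).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{moments}, assuming Theorem~\ref{selmer}]
Let $\cH=\mathrm{Hom}(\mathcal X,\F_3)$. This is the group of classes in $H^1(\Q_\infty,\F_3(\chi))$ that are trivial at every finite place. Put $r=|\cH[T]|$. For $0\ne c\in\cH[T]$, let $l(c)$ be the number of $x\in\cH$ with $Tx=c$. The three numbers of surjections are
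\begin{equation}\label{three}
\sum_c1,\qquad\sum_c(r-3),\qquad\sum_c l(c).
\end{equation}

Each $c$ descends uniquely to $H^1(\Q,\F_3(\chi))$, so $\pm c$ defines a cubic field $K$ with resolvent $F$. We obtain exactly those $K$ that are not totally ramified at any $p\ne3$ and for which $K\otimes\Q_3$ is either $\Q_3\times(F\otimes\Q_3)$ or the cubic subfield of $\Q_3(\mu_9)$. In the last case $\disc K=81\disc F$, and otherwise $\disc K=\disc F$. For each completion of $F$, the sum of $1/|\mathrm{Aut}\,K_p|$ over the allowed $K_p$ is $1/2$. So (\ref{DH}) shows that there are asymptotically half as many $K$ as $F$, and the first sum in (\ref{three}) has average 1. The fields $K$ form finitely many sets $\mathcal K$. It remains to show that, on each of them, $r$ has average 4 and $l(c)$ has average 1.

The dual $M^*=\mathrm{Hom}(M,\mu_3)$ is the permutation module $\F_3^3$ modulo the diagonal. It is an extension
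$$
0\to\F_3(\chi)\to M^*\to\F_3\to0
$$
with class $\pm c$. Over $\Q_\infty$ it has no invariants, and it splits at every finite place. Also, $H^1(\Q_\infty,\F_3)$ has no nonzero locally trivial class. It follows that the locally trivial part of $H^1(\Q_\infty,M^*)$ is $\cH/\langle c\rangle$.

Let $\cL\subset H^1(\Q_3,M^*)$ consist of the classes that die over $\Q_3\Q_\infty$. By inflation, $|\cL|=|M^*(\Q_3)|$, and $\cL$ maps onto $H^1(\Gamma,\F_3)$. Let $\cL^0$ be the kernel of this map, which has index 3. We write $\Sel$ for Selmer groups with the indicated condition at 3 and the unramified condition at all other primes. Taking $\Gamma$-invariants gives
$$
|\Sel_{\cL}(M^*)|=|(\cH/\langle c\rangle)[T]|=\frac{r+2l(c)}3,\qquad |\Sel_{\cL^0}(M^*)|=\frac r3.
$$

Let $\cL'$ be $\cL$ or $\cL^0$, and put $a=|\cL'|/(3|M^*(\Q_3)|)$, which is $1/3$ or $1/9$ respectively. Since $K$ is complex, $|M(\R)|=|M^*(\R)|=3$. The Greenberg--Wiles formula \cite[Theorem 8.7.9]{NSW} therefore reads
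$$
|\Sel_{\cL'}(M^*)|=a\,|\Sel_{\cL'^\perp}(M)|.
$$
The group on the right contains exactly three rational classes, namely $1,3,9$, because 3 is a local norm from every layer of $\Q_\infty$. The local Euler characteristic formula gives $|\cL'||\cL'^\perp|=9|M(\Q_3)||M^*(\Q_3)|$. So by Theorem~\ref{selmer} the average number of non-rational classes is $1/a$. Hence $|\Sel_{\cL'}(M^*)|$ has average $1+3a$. Thus $r/3$ has average $4/3$ and $(r+2l(c))/3$ has average 2, as required.
\end{proof}

From now on, implied constants may depend on $\epsilon>0$ and on the data in Theorem~\ref{selmer}.

\section{Small Kummer generators}

Let $\zeta$ be a primitive cube root of unity and let $k=\Q(\zeta)$. In this section $F\ne k$ is any quadratic field, $D$ is its discriminant, and $L=Fk$. A bar denotes the nontrivial automorphism of $L/k$, and $\sigma$ denotes that of $L/F$.

Let $\cS(D)$ be the group of $\xi\in L^\times/L^{\times3}$ such that $\xi\bar\xi=1$ and all valuations of $\xi$ outside $S$ are divisible by 3. Under $\sigma$ it decomposes as $\cS^+\times\cS^-$. The first factor comes from $F$, and the second is the factor $\cS^+$ for $\Q(\sqrt{-3D})$. By Scholz's theorem, both have order $\asymp|\mathrm{Cl}(F)[3]|$.

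For an algebraic number $w$, let $|w|$ be the largest absolute value of a conjugate. Define
$$
\|\xi\|=|D|^{-1/4}\min\{|w|:w\text{ is integral and }w^3\in L^\times\text{ represents }\xi\}.
$$
Minkowski's theorem gives $|D|^{-1/4}\le\|\xi\|\ll1$. If $w^3\in F$ represents $\xi\in\cS^+$, then the integers in $Fw$ form a lattice of rank 2 and covolume $\asymp|D|^{1/2}$. Taking traces from $L$ to $F$ shows that its successive minima are $\asymp|D|^{1/4}\|\xi\|^{\pm1}$.

\begin{proposition}\label{small} Let $0<H\ll1$, and let $D$ run over $|D|\le X$.\newline
(a) We have $\sum_D|\cS^+(D)|^2\ll X^{1+\epsilon}$.\newline
(b) There are $O(X^{1+\epsilon}H^2)$ pairs $(D,\xi)$ with $1\ne\xi\in\cS^\pm$ and $\|\xi\|\le H$.\newline
(c) There are $O(X^{1+\epsilon}H^2)$ triples $(D,\xi^+,\xi^-)$ with $1\ne\xi^\pm\in\cS^\pm$ and
$$\min(\|\xi^+\|,\|\xi^-\|,\|\xi^+\xi^-\|)\le H.$$
\end{proposition}

Part (a) is weaker than the bound announced by Pagano, whose proof we have not seen. The main step is the following lemma. Call $(\xi_1,\xi_2)$ a \emph{pair} if either
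\begin{enumerate}
\item[(I)] $\xi_1,\xi_2$ are independent elements of $\cS^+$, or
\item[(II)] $\xi_1=\xi^+\xi^-$ with $1\ne\xi^\pm\in\cS^\pm$, and $\xi_2=\sigma\xi_1$.
\end{enumerate}
Put $\xi_3=(\xi_1\xi_2)^{-1}\in\cS^+$ and $\xi_4=\xi_1/\xi_2$. All four classes are nontrivial.

\begin{lemma}\label{pairs} Suppose that $H_1\ll H_2\ll\min(H_3,H_4)$. The number of pairs with $|D|\asymp X$ and $\|\xi_i\|\asymp H_i$ for all $i$ is $O(X^{1+\epsilon}H_1^2)$.
\end{lemma}
\begin{proof}
Put $U=X^{1/4}$. For $i=1,2$ let $w_i$ be a shortest integer for $\xi_i$, with $w_i^3\in F$ in case (I) and $w_2^3=\sigma(w_1^3)$ in case (II). Let $w_3$ be a primitive element of the lattice of integers in $F(w_1w_2)^{-1}$; we choose it below. Then $\eta=w_1w_2w_3\in F$. Write $N_{L/k}(w_i^3)=z_i^3$, with $z_i\in\Z$, except that $z_2=\sigma z_1\in\Z[\zeta]$ in case (II). Put $\bar w_i=z_i/w_i$. Define $x_i,y_i,e_i$ by
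$$
2w_i^3=x_i+y_i\sqrt D,\quad 2\eta=x_0+y_0\sqrt D,\quad e_i\sqrt D=w_i^2\bar w_j\bar w_l-\bar w_i^2w_jw_l,
$$
where $\{i,j,l\}=\{1,2,3\}$. After multiplying the $w_i$ by 3, which affects only constants, these numbers lie in $\Z$. The exception is that in case (II) those with indices 1 and 2 are conjugate elements of $\Z[\zeta]$. Since the $\xi_i$ are nontrivial, $y_1,y_2,y_3$ and $x_1y_2-x_2y_1$ are nonzero.

\smallskip
\emph{The third point.} Let $C(x)=x_1x_2x_3-x_0^3$. The line $x+Ty$ meets $C=0$ at $T=\pm\sqrt D$, so
\begin{equation}\label{line}
C(x+Ty)=(T^2-D)(\kappa T+\kappa'),\qquad \kappa=C(y),\quad\kappa'\in\Z.
\end{equation}
We have $x_0y_i-x_iy_0=2z_ie_i$ and $x_i^2-Dy_i^2=4z_i^3$. Substituting $T=-x_i/y_i$ gives the first three coordinates of
\begin{equation}\label{third}
R:=\kappa x-\kappa'y=2(e_1^3,e_2^3,e_3^3,e_1e_2e_3),
\end{equation}
and $C(R)=0$ gives the last, which has index 0. If $C(R+Ty)=\kappa T^3+C_1T^2+C_2T$, then
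\begin{equation}\label{sextic}
C_1=-2\kappa\kappa',\qquad C_1^2-4\kappa C_2=4\kappa^4D.
\end{equation}
So when $\kappa\ne0$, the vectors $y$ and $e$ determine $D$ and the pair. For fixed $y$, the discriminant $D$ is homogeneous of degree 6 in $e$. As $D$ is fundamental, each line through 0 contains at most two possible $e$.

\smallskip
\emph{The choice of $w_3$.} As a function of $w_3$, the integer $\kappa$ is a binary cubic form, and
$$
D^{3/2}\kappa=\prod_i(w_i^3-\bar w_i^3)-(w_1w_2w_3-\bar w_1\bar w_2\bar w_3)^3.
$$
Over any field of characteristic not 3, the right side vanishes identically in $(w_3,\bar w_3)$ only if $(w_1,\bar w_1)=0$ or $(w_2,\bar w_2)=0$. By compactness, $|\kappa|\asymp|D|^{-3/2}\prod|w_i|^3$ on a sector of $w_3$ whose angle is bounded below, and the content of the form $\kappa$ is bounded at the primes in $S$. The content is prime to each $p\notin S$ with $p\nmid D$, because no prime of $k$ above $p$ divides $w_1$ or $w_2$.

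Suppose that $p\notin S$ divides $D$, and let $v$ be a valuation with $v(p)=1$. Then $v(w_1),v(w_2)\in\{0,\frac12\}$. The form $y_3$ has a double root and a simple root mod $p$. If one of the two valuations is 0, the linear form $y_0$ is nonzero mod $p$, and hence so is $\kappa=y_1y_2y_3-y_0^3$. Let $g$ be the product of the remaining primes. For $p\mid g$ we have $v(y_1)=v(y_2)=1$ and $p\mid y_0$, so the content is $p^2$. If $p^2\,\|\,\kappa$, then $v(w_3)=0$, so $v(e_1)=v(e_2)=1$ and $v(e_3)\ge1$.

Choose $w_3$ in the sector, with $y_0\ne0$, so that $\kappa$ has bounded valuation at $S$ and has the least possible valuation at each other prime dividing $D\,N_{k/\Q}(y_1y_2(x_1y_2-x_2y_1))$. The sieve of Eratosthenes, applied to one coordinate at a time in a reduced basis, provides such a $w_3$ with coordinates $O(X^\epsilon)$. Dividing out their common factor makes it primitive. Write $|w_i|\asymp UW_i$ and $W=W_1W_2W_3$, and fix a dyadic range for $W_3$. Then
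$$
W\ll X^\epsilon H_1H_2/H_3\ll X^\epsilon H_1,\qquad|\kappa|\asymp(UW)^3.
$$

Let $\kappa_0\asymp|\kappa|/g^2$ be the part of $\kappa$ prime to $g$ and to $S$. It is prime to $Dy_1y_2$. It is also prime to $\kappa'$. Indeed, at a common prime, (\ref{line}) would make $\prod(x_i+Ty_i)$ a cube. The first two factors are not proportional, so the third would vanish, contrary to the primitivity of $w_3$. By (\ref{third}), $e_1$ and $e_2$ are units mod $\kappa_0$, and
$$
(e_1/e_2)^3\equiv y_1/y_2,\qquad y_2e_1e_3\equiv y_0e_2^2\pmod{\kappa_0}.
$$
Thus, given $y$ and $g$, the vector $e/g$ lies on one of $O(X^\epsilon)$ lines mod $\kappa_0$. Each line defines a lattice of index $\kappa_0^2$ in $\Z^3$ or $\Z[\zeta]\times\Z$.

We have $|y_i|\ll UW_i^3$, $|y_0|\ll UW$ and $|e_i|\ll U^2WW_i$. By (\ref{sextic}), the last bound is attained up to a constant for some $i$. Also by (\ref{sextic}), and by what we know at $g$ and $\kappa_0$, the greatest common divisor of the $e_i$ is $g$ times a bounded factor.

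\smallskip
\emph{The count.} Fix $y$, $g$ and one of the lattices, and consider the lattice points in the box that contains $e/g$. If they span a line, at most two of them come from pairs. If they span the whole space, their number is
$$
\ll U^6W^4g^{-3}\kappa_0^{-2}\asymp g/W^2.
$$
Suppose that they span a plane, that there are $N$ of them, and that one of them comes from a pair. The cross product of two shortest independent vectors is divisible by $\kappa_0$. Dividing by $\kappa_0$, we obtain $0\ne a\in\Z[\zeta]^3$ with $a\cdot e=0$ and $|a_i|\ll U/(W_iN)$. The vector
$$
u=(w_2\bar w_3,\ w_3\bar w_1,\ w_1\bar w_2)
$$
satisfies $u\times\bar u=-\sqrt D\,e$. Hence $u\cdot e=0$, and $u$ is not proportional to a vector over $k$. Therefore $u\times a=w_4e$ with $w_4\ne0$. The ratios of the $u_i$ lie in $L$, so $w_4^3$ represents $\xi_4$. Moreover $|w_4|\ll U/(WN)$, and $w_4$ has a denominator $O(g)$. It follows that $N\ll g/(WH_4)$.

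The coordinates of $y$ are nonzero and three of them are divisible by $g$, so there are $O(XW^4/g^3)$ choices of $y$. The number of pairs is therefore
$$
\ll X^{1+\epsilon}\sum_g\frac{W^4}{g^3}\Big(1+\frac g{W^2}+\frac g{WH_4}\Big).
$$
Since $W\ll X^\epsilon H_1$ and $H_1\ll H_4\ll1$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{small}]
We may assume that $|D|\asymp X$. For (b) it suffices to treat $\cS^+$. A shortest $w$ gives integers with $x^2-Dy^2=4z^3$, $0<|y|\ll X^{1/4}$ and $0<|z|\ll H^2X^{1/2}$. As above, a prime outside $S$ that divides both $y$ and $z$ divides $y$ only once, and $\gcd(y,z)$ is bounded at $S$. So $x$ lies in $O(X^\epsilon\gcd(y,z))$ classes mod $y^2$. Also, $|x|$ lies in an interval of length $O(X^{1/2}|y|)$. Summing $X^{1/2+\epsilon}\gcd(y,z)/|y|$ over $y$ and $z$ proves (b).

Given two independent elements of $\cS^+$, apply Lemma~\ref{pairs} to generators of the two smallest of the four cyclic subgroups in their span. For dependent elements use (b). This proves (a). It also shows that the bound in (b) still holds when $D$ is weighted by $|\cS^+(D)|\asymp|\cS^-(D)|$. That gives (c) when $\|\xi^+\|\le H$ or $\|\xi^-\|\le H$. The remaining triples are covered by case (II) of the lemma.
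\end{proof}

\section{Pairs of matrices}

Let $f=nT^3+bT^2+cT+d$ be separable, and let $\vartheta$ be the image of $T$ in the algebra $K$ defined by $f$. Let $P_f$ be the characteristic polynomial of $\vartheta+b/3n$. Put
$$
\vartheta_2=n\vartheta^2+b\vartheta,\qquad R_f=\langle1,n\vartheta,\vartheta_2\rangle,\qquad J_f=\langle1,\vartheta,\vartheta_2\rangle.
$$
The $\vartheta_2$-coordinate of $x\in K$ is $\Tr(x/f'(\vartheta))$.

We recall the Delone--Faddeev correspondence over $\Z$ or $\Z_p$ (see \cite{BST}). If $f$ is integral, then $R_f$ is a ring of discriminant $\disc f=n^4\disc P_f$. The module $J_f=R_f+R_f\vartheta$ is dual to $R_f$ under $\Tr(xy/f'(\vartheta))$, and it is invertible when $f$ is primitive. Over $\Z$, the polynomials $f$ with $n>0$, up to integer translation of $T$, correspond to cubic rings $R$ with a primitive element $\alpha=n\vartheta$ of $R/\Z$ such that $[R:\Z[\alpha]]=n$.

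Let $V=\mathfrak{sl}_3$, with the quadratic form $\Tr(Z^2)/2$, and let $G=\mathrm{Spin}(V)$. Conjugation gives $\iota:\SL_3\to G$. Let $\Omega\subset\wedge^2V$ be the variety of nonzero $\omega=A\wedge B$ for which the plane $\Pi=\langle A,B\rangle$ is totally isotropic. Attach to $\omega$ the matrix and the ternary cubic form
$$
\theta=AB-BA,\qquad\varphi(x)=\det(x,Ax,Bx).
$$
Let $P$ be the characteristic polynomial of $\theta$. Call $\omega$ \emph{regular} if $\disc P\ne0$.

\begin{lemma}\label{normal} If $\theta=\mathrm{diag}(t_1,t_2,t_3)$ with distinct $t_i$, then $\omega=A\wedge B$ with
$$
A=\sum a_iE_{i,i+1},\qquad B=\sum b_iE_{i+1,i},\qquad 3a_ib_i=t_i-t_{i+1}\quad(i\bmod3).
$$
Moreover, $\varphi=-\sum a_{i-1}b_ix_i^3$, and $\det(xA+yB)$ has discriminant $-\disc(P)/27$.
\end{lemma}
\begin{proof}
Every element of $\Pi$ has scalar cube, so $A^3$ and $A^2B+ABA+BA^2$ are scalars. Multiplying the second by $AB$ and taking traces gives $\Tr(A^2BAB)=0$, and hence $\Tr(A\theta^2)=0$. Also $\Tr A=\Tr(A\theta)=0$. So $A$ has zero diagonal, and so does $B$.

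The vanishing of the off-diagonal entries of $\theta$ says that the three vectors $(A_{i,i+1},B_{i,i+1})$ are proportional, and likewise the three vectors $(A_{i+1,i},B_{i+1,i})$. The two directions are independent because $\theta\ne0$. A change of basis of $\Pi$ now gives $A$ and $B$ the stated shape. Then $t_i=a_ib_i-a_{i-1}b_{i-1}$ and $\sum a_ib_i=\Tr AB=0$, and the formulas follow.
\end{proof}

So over an algebraically closed field, the diagonal torus is transitive on the $\omega$ with a given regular diagonal $\theta$. The stabilizer is its 3-torsion, and $\omega$ is determined by $(\theta,\varphi)$.

For $f$ as above, let $\omega_f=A\wedge B$, where in the basis $1,\vartheta,\vartheta_2$ of $K$,
\begin{equation}\label{base}
A=\begin{pmatrix}0&-1/n&0\\0&0&1\\0&0&0\end{pmatrix},\quad
B=\frac16\begin{pmatrix}2c&3d-bc/n&2bd-2c^2\\-2b&2c&bc+3dn\\6&-2b/n&-4c\end{pmatrix}.
\end{equation}
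A calculation shows that $\omega_f\in\Omega$ and that $\theta$ is multiplication by $\vartheta+b/3n$. The derivative of $\varphi$ at $1$ is the $\vartheta_2$-coordinate. Since $\varphi$ is diagonal in an eigenbasis, $\varphi(x)=\Tr(x^3/3f'(\vartheta))$.

Now fix $n$, and let $\omega\in\Omega(E)$ have $P=P_f$. Identify $E^3$ with $K$ as a module over $E[\theta]$. Then
$$
\varphi(x)=\Tr\big(\delta x^3/3f'(\vartheta)\big)
$$
for some $\delta\in K^\times$. If $\nu$ is the determinant of the basis $1,\vartheta,\vartheta_2$, then Lemma~\ref{normal} gives $N\delta=\nu^3$. Changing the identification multiplies $(\delta,\nu)$ by $(\beta^3,N\beta)$. Every $(\delta,\nu)$ occurs, because $(\theta,\varphi)$ determines $\omega$. By (\ref{kummer}), we have proved the following.

\begin{proposition}\label{orbits} The $\SL_3(E)$-orbits on $\Omega(E)$ with a given separable $P$ correspond to the elements $\delta$ of $H^1(E,M)$. The stabilizer of each is $M(E)$.
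\end{proposition}

We need some standard facts about triality (see \cite[Chapters VIII and X]{KMRT}). Identify $\wedge^2V$ with the Lie algebra of $G$. Then $\Omega$ is the minimal nilpotent orbit, of dimension 10. The decomposition
$$
\wedge^2V=\mathfrak{sl}_3\oplus\mathrm{Sym}^3\oplus(\mathrm{Sym}^3)^*
$$
is a $\Z/3\Z$-grading, and $\theta$ and $\varphi$ are two of the three components of $\omega$. Each cubic summand generates the other, so $\iota(\SL_3)$ is a maximal connected subgroup of $G$.

The grading defines an automorphism $\tau$ of $G$ over $k$. It fixes $\iota(\SL_3)$ and sends $(\theta,\varphi)$ to $(\theta,\zeta\varphi)$. It is outer, since its fixed group has rank 2. Let $\Pi'$ be the plane of $\tau\omega$. The stabilizer $G_\omega$ of a rational $\omega$ is an extension of
\begin{equation}\label{levi}
\SL(\Pi)\times\mathrm{Res}_{k/\Q}\SL(\Pi')
\end{equation}
by a unipotent group.

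Let $K\in\mathcal K$ have quadratic resolvent $F\ne k$, and let $\delta\in H^1(\Q,M)$ be unramified outside $S$. Let $\xi^+\in\cS^+$ be the image of $\delta$ in $H^1(\Q,\mu_3\otimes\chi)$. It is trivial exactly when $\delta$ is rational. Let $\xi^-\in\cS^-$ be a Kummer generator for $KL/L$. The map $(K,\delta)\mapsto(D,\xi^+,\xi^-)$ has bounded fibers.

\begin{lemma}\label{splitting} Let $\omega$ lie in the orbit given by $\delta$. After inverting $\xi^-$ if necessary, the splitting fields over $L$ of the binary cubic forms $\det|_\Pi$ and $\det|_{\Pi'}$ have Kummer generators $\xi^+$ and $\xi^+\xi^-$.
\end{lemma}
\begin{proof}
By Lemma~\ref{normal}, $M/\mu_3$ acts simply transitively on the three zeros of $\det|_\Pi$. For $\omega_f$ one zero is rational, since $\det A=0$ in (\ref{base}). So in general the zeros form the torsor given by the image of $\delta$. Applying $\tau$ multiplies $(\delta,\nu)$ by $(\zeta,1)$. The element $\zeta$ has the cube root $\zeta^{1/3}(1,1,\zeta^{-1})$, of norm 1. Its coboundary mod $\mu_3$ is a nontrivial character of $\mathrm{Gal}(KL/L)$.
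\end{proof}

\section{Lattices}

Fix $n$ and a prime $p\notin S$, with valuation $v$. A \emph{structure} is a triple $(I,\ell,r)$. Here $I\subset\Q_p^3$ is a lattice of volume 1, $\ell$ is a primitive row vector in its dual, and $r$ generates $n^{-1}\Z_p/\Z_p$. We identify $(I,\ell,r)$ with $(I,\ell',u^{-3}r)$ when $u$ is a unit and $\ell'\equiv u\ell\pmod n$. For $p\nmid n$, a structure is just a lattice.

The cross product of two row vectors is a column vector, so we can define
$$
t(Z)=Z+r(\ell\times\ell Z)\ell,\qquad\Lambda=t(\mathfrak{sl}(I)).
$$
The map $t$ is a unipotent isometry of $V$, which we lift to a unipotent element of $G$. Its logarithm lies in a cubic summand, so $\tau$ replaces $r$ by $\zeta^{\pm1}r$. The correction term has rank at most 1, so $n\det$ is integral on $\Lambda$.

A traceless $Z$ lies in $\Lambda$ exactly when $\ell Z$ and $Z-r(\ell\times\ell Z)\ell$ are integral. For such $Z$, changing $\ell$ mod $n$ changes $\ell Z$ mod $n$ by a multiple of $\ell$. Hence $\Lambda$ depends only on the structure. We say that the structure \emph{contains} $\omega$ if $\omega\in\wedge^2\Lambda$.

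Suppose that it contains a regular $\omega=A\wedge B$, where $A=t(A_0)$ and $B=t(B_0)$ lie in $\Lambda$. Put
$$
b_0=\det(\ell,\ell A,\ell B),\qquad \mathbf v=A(\ell\times\ell B)-B(\ell\times\ell A)-\ell A\times\ell B\in I.
$$
These depend only on $\omega$ and $\ell$, and $\ell\mathbf v=-3b_0$. Cramer's rule gives
\begin{equation}\label{polar}
\vartheta:=\theta-rb_0=[A_0,B_0]+r\mathbf v\ell.
\end{equation}
The minors of $T-\vartheta$ are linear in $r$. So $f=n\det(T-\vartheta)$ is integral, and so is
$$
n\,\mathrm{adj}(T-\vartheta)=nT^2+(n\vartheta+b)T+\vartheta_2+c.
$$
Thus $I$ is a module over $R=R_f$. We call $R$ the \emph{ring} of the structure.

Let $I_1=\{x\in I:\ell x\in n\Z_p\}$. Both $A$ and $B$ map $I_1$ into $I$. For $x\in I_1$ and $y\in I$, the derivative of $\varphi$ at $x$ in the direction $y$ is congruent mod $\Z_p$ to
$$
r(\ell y)\big(\det(x,\ell\times\ell A,Bx)+\det(x,Ax,\ell\times\ell B)\big).
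$$
Modulo $n$, the two determinants are $(\ell Ax)(\ell Bx)$ and its negative. So the derivative, which is $\Tr(\delta x^2y/f'(\vartheta))$, is integral. This means that
\begin{equation}\label{cube}
\delta II_1^2\subseteq J_f.
\end{equation}

If $p\nmid n$ or $\mathbf v\notin pI$, then $I_1=I\cap\vartheta^{-1}I$. In this case $I$ and $\vartheta$ determine the line of $\ell$ mod $n$, and then (\ref{polar}) determines $r$. This applies whenever $f$ is primitive. Note also that $\omega$ and $R$ determine $\vartheta$ mod $\Z_p$, because replacing $\vartheta$ by $\vartheta+s$ changes $\vartheta_2$ by $-sn\vartheta$ plus a scalar.

If $f$ is primitive and $I=\beta R$, then $I_1=\beta J_f^{-1}$. Since $I$ has volume 1, the number $\nu nN\beta$ is a unit. Comparing norms in (\ref{cube}), we obtain
\begin{equation}\label{equal}
\delta\beta^3R=J_f^3.
\end{equation}

\begin{proposition}\label{good} Suppose that $v(n^4\disc P)\le1$. If $P=P_f$ for an integral $f$ with leading coefficient $n$, and $\delta$ is unramified, then exactly one structure contains $\omega$. Otherwise none does.
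\end{proposition}
\begin{proof}
The ring of any such structure is maximal, so (\ref{equal}) applies and determines $I$. This proves uniqueness. It also shows that $(\delta)$ is the cube of an ideal. As $K$ is not totally ramified, $\delta$ is then unramified.

Conversely, (\ref{base}) shows that $\omega_f$ is contained in the structure with $I=J_f$, $\ell=(0,1,0)$ and $r=-1/n$. If $\delta$ is unramified, then $\omega$ is conjugate to $\omega_f$ over an unramified extension. The uniqueness proof is valid over that extension. So the structure there is Galois stable, and it descends to $\Q_p$.
\end{proof}

\begin{corollary}\label{stab} An element of $\SL_3(\Q_p)$ that preserves $\Lambda$ preserves $I$ and the line of $\ell$ mod $n$.
\end{corollary}
\begin{proof}
The group $\mathrm{GL}(I)$ is transitive on the pairs $(\ell,r)$. So every structure contains a conjugate of an $\omega_f$ with $p\nmid\disc f$. Now use uniqueness.
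\end{proof}

The next estimate is used only in the sieve.

\begin{lemma}\label{bad} Suppose that $v(n)\le1$. There are numbers $m(R)\ge1$, depending only on $R$, such that each regular $\omega$ is contained in at most $m(R)$ structures with ring $R$. They satisfy $m(\cO_K)\ll1$ and, for $j\ge1$,
$$
\sum_{[\cO_K:R]=p^j}m(R)\ll(j+1)^{O(1)}p^{2j-1-j/6}.
$$
\end{lemma}
\begin{proof}
Let $R$ have index $p^j$. Since $p>3$, some $\beta\in I$ generates $\cO_KI$. By (\ref{cube}), $\delta\beta^3\in p^{-3}\cO_K$. The volume condition gives $v(N(\delta\beta^3))=O(j+1)$. So there are $O((j+1)^3)$ choices for $\cO_KI$.

Fix this ideal and scale it to be $\cO_K$. If $I$ has index $p^i$, then the units in $I$ have measure $\gg p^{-i}$. So the number of such $I$ is $O(p^i)$ times the number that contain 1. The latter correspond to subgroups of order $p^{j-i}$ in $\cO_K/R$. This group has two generators, so there are $O(p^{j-i})$ of them. Altogether there are $O((j+1)^4p^j)$ choices for $I$. If $j=1$, then $f$ is primitive and $I$ is $\beta\cO_K$ or $\beta R$, so (\ref{equal}) improves the bound to $O(1)$.

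The lattice $I$ determines the structure unless $v(n)=1$ and $\mathbf v\in pI$. In that case $f/p$ is integral, and $I$ is a module over $R'=\Z_p[\vartheta]$. This ring has index $p^{j-2}$, and $R=\Z_p+pR'$. There are fewer than $p^3$ choices for $(\ell,r)$, and hence $O((j+1)^4p^{j+1})$ structures.

When $j=2$ we can save a factor $p$ here. The number $b_0$ is the value at $\ell$ of a ternary cubic form attached to $\omega$. By Lemma~\ref{normal}, applied to the transposes, its invariant of degree 6 is a unit times $\disc P$. Since $R'$ is maximal, $v(\disc P)\le2$, so the coefficients of the form do not all lie in $p\Z_p$. As $p\mid b_0$, the point $\ell$ mod $p$ lies on a fixed cubic curve. This leaves $O(p^2)$ choices for $(\ell,r)$.

The zeta function counting orders is the $p$-factor of $\zeta_K(s)\zeta(2s)\zeta(3s-1)/\zeta_K(2s)$ \cite{DW}. So there are at most $(j+1)^{O(1)}p^{\lfloor j/3\rfloor}$ orders of index $p^j$. The sum in the lemma is therefore $O(1)$ for $j=1$ and $O(p^2)$ for $j=2$. For $j\ge3$ it is at most $(j+1)^{O(1)}p^{(4j+1)/3}$. Each of these bounds suffices.
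\end{proof}

\section{Equidistribution}

We use Tamagawa measures, and write $[G]=G(\Q)\backslash G(\A)$. The spaces $[G]$, $[\SL_3]$ and $[G_\omega]$ have volume 1. By (\ref{levi}), $G_\omega$ has trivial first Galois cohomology, so $G$ is transitive on the points of $\Omega$ over every field of characteristic 0. For $p\notin S$, the group $G(\Z_p)$ is transitive on the set $\Omega(\Z_p)$ of primitive points, by Lang's theorem. Let $\gamma_p$ be the volume of the stabilizer in $\SL_3(\Z_p)$ of a line mod $n$.

For $g\in G(\A)$, let $V_g=V(\Q)\cap g_fV(\widehat\Z)$, with the norm $\|Z\|=|g_\infty^{-1}Z|$. Let $\hgt(g)$ be the reciprocal of its shortest nonzero length. In the same way $\tau g$ defines a lattice $V_{\tau g}$ over $\Z[\zeta]$.

We use the following case of \cite[Theorem 1.5]{EMMV}. It applies because $G$ and $\SL_3$ are simply connected and $\iota(\SL_3)$ is maximal. There is $c_0>0$ such that, for all $t\in G(\A)$ and $\Phi\in C_c^\infty([G])$,
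\begin{equation}\label{EMMV}
\int_{[\SL_3]}\Phi(\iota(h)t)\,dh-\int_{[G]}\Phi\ \ll\ \mathrm{vol}(t)^{-c_0}\,\mathrm{Sob}(\Phi).
\end{equation}
Here $\mathrm{vol}(t)^{-1}$ is, up to a constant, the measure of the set of $h$ for which $t^{-1}\iota(h)t$ lies in a fixed bounded neighborhood of 1. The Sobolev norm $\mathrm{Sob}(\Phi)$ is bounded polynomially in the level of $\Phi$, the largest height on its support, and the size of its derivatives up to a fixed order.

Let $n_0$ be the part of $n$ prime to $S$, and assume that $n_0\asymp n$. For $u\in(\Z/n_0\Z)^\times$, let $t_u\in G(\A)$ be the element $t$ of Section 5 with $\ell=(1,0,0)$ and $r=u/n_0$ at each $p\mid n_0$, and the identity elsewhere. Corollary~\ref{stab} gives $\mathrm{vol}(t_u)\gg n^2$.

Let $Y$ be large, and from now on put $W=Y^2$. Consider functions $\Psi=\prod\Psi_v\ge0$ on $\Omega(\A)$ of the following kind.
\begin{enumerate}
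\item[(a)] $\Psi_\infty(\omega)=\Psi^0(W^2\omega)$, where $\Psi^0$ lies in a fixed bounded set of smooth functions supported in a fixed compact set of regular elements.
\item[(b)] For $p\in S$, $\Psi_p$ lies in a fixed finite subset of $C_c^\infty(\Omega(\Q_p))$.
\item[(c)] The other $\Psi_p$ are indicator functions of subsets of $\Omega(\Z_p)$ defined modulo an integer $q$.
\end{enumerate}
The invariant volume form on $\Omega$ is the fifth power of the symplectic form, so it is homogeneous of degree 5. Hence $\int\Psi\ll W^{-10}$.

\begin{lemma}\label{height} There is a constant $C$ with the following property. Suppose that $\omega\in\Omega(\Q)$ and $\Psi(g^{-1}\omega)\ne0$. If neither $V_g\cap\Pi$ nor $V_{\tau g}\cap\Pi'$ has a nonzero vector shorter than $Y^{-4}$, then $\hgt(g)\le Y^C$.
\end{lemma}
\begin{proof}
Translating by $G(\Q)$, we may take $\omega$ to be a fixed point. Then $g=g'g''$ with $g'\in G_\omega(\A)$, where $g''_f$ lies in a fixed compact set and $g''_\infty$ has size $Y^{O(1)}$. Up to a distortion $Y^{O(1)}$, the two lattices are those attached to the image of $g'$ in (\ref{levi}). Apply reduction theory for $\SL_2$ over $\Q$ and over $k$, and the compactness of the adelic quotient of a unipotent group. Modulo $G_\omega(\Q)$, the element $g'$ then has bounded finite part, and real part of size $Y^{O(1)}$.
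\end{proof}

Let $0\le\Xi\le1$ be a smooth function on $[G]$, of fixed level and with bounded derivatives, equal to 1 where $\hgt\le Y^C$ and to 0 where $\hgt\ge Y^{C+1}$.

\begin{proposition}\label{equi} We have
\begin{multline*}
\int_{[\SL_3]}\Xi(\iota(h)t_u)\sum_{\omega\in\Omega(\Q)}\Psi(t_u^{-1}h^{-1}\omega)\,dh\\
=\int_{\Omega(\A)}\Psi+O\big(W^{-10}Y^{-1}+n^{-2c_0}(qY)^{O(1)}\big).
\end{multline*}
\end{proposition}
\begin{proof}
Apply (\ref{EMMV}) to $\Phi(g)=\Xi(g)\sum_\omega\Psi(g^{-1}\omega)$. On the support of $\Xi$ the sum has at most $Y^{O(1)}$ terms, so $\mathrm{Sob}(\Phi)\ll(qY)^{O(1)}$. Without the factor $\Xi$, the integral over $[G]$ unfolds to $\int\Psi$ times the volume of $[G_\omega]$. As we move over $[G_\omega]$, the two lattices of Lemma~\ref{height}, dilated by $W$, are Haar distributed with covolume $\asymp1$. So $\Xi=1$ outside a subset of $[G_\omega]$ of measure $O(1/Y)$.
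\end{proof}

\section{Counting}

We now prove Theorem~\ref{selmer}. Let $X$ be large, let $U=X^{1/4}$, and let $Y$ be a sufficiently small fixed power of $X$. An error is \emph{negligible} if it is $O(X^{1-c}W^2)$ for some $c>0$.

\smallskip
\emph{Marked fields.} Fix $0\le\psi\in C_c^\infty(0,\infty)$. Fix a smooth function $\rho\ge0$, not identically zero, with compact support in the set of real monic traceless cubics $P$ such that $\R[T]/(P)\simeq K_\infty$. Write $W^2P$ for the polynomial whose roots are $W^2$ times those of $P$, and put
$$
\rho_n(P)=\rho(W^2P)\,\psi(n^4|\disc P|/X).
$$
This vanishes unless $n\asymp UW^3$. We use only those $n>0$ whose $p$-part, for each $p\in S$, is the least index of a monogenic order of $K_p$. Note that
\begin{equation}\label{total}
\sum_n n^3W^{-10}\ll XW^2.
\end{equation}

Let $f\in\Z_p[T]$ have leading coefficient $n$. For $p\in S$, call $f$ \emph{good} if $R_f\simeq\cO_{K_p}$. For $p\notin S$, call it good if $p^2\nmid\disc f$. Let $a_p$ be the indicator function of the set of $P_f$ with $f$ good. A good $f$ is determined by $P_f$ up to integral translation. For $p\in S$, the function $a_p$ does not depend on $n$. Put
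$$
I(n)=\int_{\A^2}\rho_n\prod_pa_p\,dP.
$$

For a cubic ring $R$, let $b(R)=\sum\rho(W^2P_f)$, summed over the primitive $\alpha\in R/\Z$ whose index $n$ is allowed. Project $R/\Z$ to the traceless elements and divide by $|\disc R|^{1/4}$. This gives a lattice of fixed covolume. If $\alpha'$ is the image of $\alpha$, then $P_f$ is the characteristic polynomial of $\alpha'/|\disc\alpha'|^{1/2}$. So the summand is a fixed smooth compactly supported function of $\alpha'/W$. It follows that $b(R)\ll W^2$ for every $R$.

If $R=\cO_K$ with $K\in\mathcal K$, the Lagrange resolvent of $\alpha$ shows that the lattice has minimum $\gg\|\xi^-\|$. Counting primitive vectors in fixed congruence classes therefore gives
\begin{equation}\label{marks}
b(\cO_K)=c_1W^2\big(1+O(X^\epsilon/Y)\big)\quad\text{if }\|\xi^-\|\ge1/Y.
\end{equation}
Here $c_1>0$ depends only on $\rho$ and the $K_v$.

An $f$ that is good everywhere and has $\rho_n(P_f)\ne0$ is irreducible. Otherwise two conjugates of $\alpha$ would differ by $\gg X^{1/2}$, whereas they differ by $O(UW)$. Its field is neither cyclic nor pure, since its discriminant is large and squarefree outside $S$.

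We will show that, up to negligible errors,
\begin{align}
\sum_{K\in\mathcal K}\psi(|\disc K|/X)\,b(\cO_K)\,s(K)&=\mathfrak m\sum_nI(n),\label{with}\\
\sum_{K\in\mathcal K}\psi(|\disc K|/X)\,b(\cO_K)&=\sum_nI(n).\label{without}
\end{align}

\smallskip
\emph{Test functions.} The group $\SL_3(\Q_v)$ acts properly on the regular elements, and the map from orbits to polynomials $P$ is a local homeomorphism. So we may prescribe the orbital integrals $\int\Psi_v(h^{-1}\omega)\,dh$. At infinity we make them equal to $\rho_n(P)$. At $p\in S$ we make them $a_p(P)$ if $\delta\in\cL_p$, and 0 otherwise. The class $\delta$ depends on $n$ only modulo cubes, so conditions (a) and (b) of Section 6 can be met.

Let $q_n$ be the product of the primes $p\notin S$ with $p^2\mid n$. Let $m$ be squarefree and prime to $S$ and $q_n$. For $p\notin S$, let $\Psi_p$ be the indicator function of the set of $\omega\in\Omega(\Z_p)$ for which $n^4\disc P(t_u\omega)$ is divisible by $p^2$ if $p\mid m$, and not divisible by $p^2$ if $p\mid q_n$. By (\ref{polar}), these are conditions modulo $q=(mq_n)^2$.

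Define $N(n,m)$ by summing the left side of Proposition~\ref{equi} over $u$ and dividing by $\prod_{p\notin S}\gamma_p$. Define $N^*(n,m)$ in the same way from $\int\Psi$. The number of $u$, divided by $\prod\gamma_p$, is $O(n^3)$. Put
$$
N(n)=\sum_m\mu(m)N(n,m),\qquad N^*(n)=\sum_m\mu(m)N^*(n,m).
$$
These impose the condition $p^2\nmid n^4\disc P$ at every $p\notin S$.

The normalization has the following meaning. Sum the orbital integral of $\mathbf 1_{t_u\Omega(\Z_p)}$ over $u$ mod $p^{v(n)}$, and divide by $\gamma_p$. The result is the number of structures that contain $\omega$ as a primitive vector. In the situation of Proposition~\ref{good} primitivity is automatic, because $\disc P$ has degree 6 in $\omega$.

\smallskip
\emph{Unfolding.} If $\Xi$ were omitted, Propositions~\ref{orbits} and \ref{good} would show that $\sum_nN(n)$ is the left side of (\ref{with}), with the rational classes included. We must find the effect of $\Xi$.

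Let $g=\iota(h)t_u$, and let $\omega$ be a point that contributes. The binary cubic form $\Delta=n\det$ is integral on $V_g\cap\Pi$. Its discriminant is $-\disc(K)/27$ times the sixth power of a rational number of bounded height. Let $\Delta^*$ be its cubic covariant. For a nonzero lattice vector $Z$, the two numbers
$$
\tfrac12\Big(\Delta^*(Z)\pm\Delta(Z)\sqrt{-27\disc\Delta}\Big)
$$
are nonzero integers of $L$. By Cardano's formula they are Kummer generators for the splitting field of $\Delta$. Since $n\asymp UW^3$ and $W^2g_\infty^{-1}\omega$ lies in a fixed compact set of regular elements, the larger of them has size $\asymp(UW\|Z\|)^3$. Lemma~\ref{splitting} now gives $\|\xi^+\|\ll W\|Z\|$. The same argument applies to $V_{\tau g}\cap\Pi'$, with $\xi^+\xi^-$ in place of $\xi^+$.

By Lemma~\ref{height}, it follows that $\Xi(g)=1$ whenever $\|\xi^+\|$ and $\|\xi^+\xi^-\|$ are at least $1/Y$. The other non-rational classes contribute $O(X^{1+\epsilon}W^2/Y^2)$ by Proposition~\ref{small}(c).

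If $\delta$ is rational, then $\Delta(Z)=0$ for some primitive $Z$. In a basis starting with $Z$ we have $\Delta=y(b_1x^2+\cdots)$. Then $b_1^2\mid\disc\Delta$, so $b_1$ is bounded, and so is $\Delta^*(Z)=\pm2b_1^3$. Hence $\|Z\|\ll1/U$ and $\Xi(g)=0$. We have shown that $\sum_nN(n)$ differs negligibly from the left side of (\ref{with}).

\smallskip
\emph{The main term.} On the regular elements, the ratio of the invariant volume form to $dh\wedge dP$ is a nowhere vanishing regular function of $P$. So it is $c_2(\disc P)^e$ with $c_2\in\Q^\times$. Both forms are homogeneous of degree 5, so $e=0$. Therefore
\begin{equation}\label{fiber}
\int_{\Omega(\Q_v)}\Psi_v=|c_2|_v\int\sum_{\delta\in H^1(\Q_v,M)}\frac1{|M(\Q_v)|}\int_{\SL_3(\Q_v)}\Psi_v(h^{-1}\omega_{P,\delta})\,dh\,dP,
\end{equation}
where $\omega_{P,\delta}$ represents the orbit. The left side is unchanged under translation by $t_u$. At $p\notin S$ there are $|M(\Q_p)|$ unramified classes, and $H^1(\R,M)=0$. So Proposition~\ref{good} and the product formula give
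$$
N^*(n)=\mathfrak m\,I(n).
$$

\smallskip
\emph{The sieve.} Take $Y$ small enough that the error in Proposition~\ref{equi} is $O(W^{-10}/Y)$ for all $q\le Y^4$. Dropping all conditions outside $S$, we find that $N(n)$ and $N^*(n)$ are $O(n^3W^{-10})$. The $n$ with $q_n>Y$ have density $O(1/Y)$, so they are negligible. For the other $n$, the sum of $N(n,m)-N^*(n,m)$ over $m\le Y^{1/2}$ and over $n$ is negligible, by Proposition~\ref{equi} and (\ref{total}).

Consider next the sum of $N(n,m)$ over $m>Y^{1/2}$. An orbit that contributes, together with a structure at each $p\notin S$, determines a cubic ring $R$ with a marked element. Write
$$
\disc R=Df_0^2i^2\asymp\pm X,
$$
where $i=[\cO_K:R]$ and $D$ is a fundamental discriminant or 1. Then $m\mid f_0i$. Given $D$ and $f_0$, there are $O(X^\epsilon|\cS^+(D)|)$ algebras $K$ by class field theory; for $D=1,-3$ we replace $|\cS^+(D)|$ by 1. The class $\delta$ is unramified outside $S$ and the primes dividing $f_0i$, so it too has $O(X^\epsilon|\cS^+(D)|)$ possibilities. Each $R$ has $O(W^2)$ markings.

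At a prime $p\notin S$ with $p^2\nmid\disc R$, the structure is unique. At the other primes outside $S$ we have $v(n)\le1$, so Lemma~\ref{bad} applies. Using Proposition~\ref{small}(a) for the sum over $D$, we obtain the bound
$$
X^{1+\epsilon}W^2\sum_{f_0i>Y^{1/2}}\frac1{f_0^2\,i^{1/6}\,\mathrm{rad}(i)}\ll X^{1+\epsilon}W^2Y^{-1/14}.
$$
This is negligible.

For the corresponding sum of $N^*(n,m)$, let $\beta_p$ be the proportion of $\Omega(\Z_p)$ on which $p^2\mid n^4\disc P(t_u\omega)$, averaged over $u$. The binary cubic forms over $\Z_p$ with a given ring $R$ have measure $O(|\disc R|_p)$. Among those with leading coefficient $n$, they therefore have measure $O(p^{v(n)}|\disc R|_p)$. When $v(n)\le1$, equation (\ref{fiber}) and Lemma~\ref{bad} give
$$
\beta_p\ll p^{v(n)}\sum_{p^2\mid\disc R}m(R)\,|\disc R|_p\ll p^{v(n)-7/6}.
$$
Hence
$$
\sum_{m>Y^{1/2}}\prod_{p\mid m}\beta_p\le Y^{-1/14}\prod_p(1+p^{1/7}\beta_p)\ll X^\epsilon Y^{-1/14}.
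$$
By (\ref{total}) this tail is negligible too, and (\ref{with}) is proved.

The proof of (\ref{without}) uses the same sieve, with neither classes nor structures. For fixed $n$ and $b$ mod $3n$, the coefficients $c$ and $d$ range over intervals of lengths $\asymp U/W$ and $\asymp U/W^3$. These are much longer than the modulus $q$, so an elementary lattice point count replaces Proposition~\ref{equi}. The tails are bounded as above, since $m(R)\ge1$.

\smallskip
\emph{Conclusion.} Subtract $\mathfrak m$ times (\ref{without}) from (\ref{with}). By (\ref{marks}) and Proposition~\ref{small}, we may replace $b(\cO_K)$ by $c_1W^2$ with a negligible error. Thus, for some $c>0$,
$$
\sum_{K\in\mathcal K}\psi(|\disc K|/X)\big(s(K)-\mathfrak m\big)\ll_\psi X^{1-c}.
$$
Since $s(K)\ge0$, we may let $\psi$ approximate the indicator function of $[\frac12,1]$ from above and from below. Summing over dyadic intervals and using (\ref{DH}) completes the proof of Theorem~\ref{selmer}. \qed

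\section{The split and inert cases}

Assume that $3\nmid d$. Let $h^-$ be the class number of $\Q(\sqrt{-d})$, and let $h^+$, $\varepsilon_0$ and $D$ be the class number, fundamental unit and discriminant of $\Q(\sqrt{3d})$. We recall \cite[Proposition 1]{HW}. If 3 splits, then $\lambda\ge2$ exactly when $3\mid h^+$ or $\log_3\varepsilon_0\equiv0\pmod9$. If 3 is inert and $3\mid h^-$, then $\lambda\ge2$ exactly when
\begin{equation}\label{inert}
h^-\equiv\frac{h^+\log_3\varepsilon_0}{\sqrt D}\pmod9.
\end{equation}

\begin{corollary} (a) Among the fields in which 3 splits, those with $\lambda\ge2$ have lower density at least $7/16$. Those with $3\nmid h^+$ and $\log_3\varepsilon_0\equiv0\pmod9$ have lower density at least $13/48$.\newline
(b) Among the fields in which 3 is inert, those for which $3\mid h^-$ and (\ref{inert}) fails have lower density at least $1/4$. Those for which $3\mid h^-$ and (\ref{inert}) holds have upper density at most $3/16$.
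\end{corollary}
\begin{proof}
Applied to totally real cubic fields, (\ref{DH}) shows that $3\mid h^+$ has upper density at most $1/6$. The rest follows from Theorem~\ref{densities}.
\end{proof}

By \cite[Theorem 4]{HW}, the unit $\varepsilon_1$ constructed there therefore gives a second unramified cubic extension for at least $13/48$ of the split fields.

We have not shown that the densities in Theorem~\ref{densities} exist. Nor have we shown that $\lambda'\ge2$ has positive density, because the third average in Theorem~\ref{moments} could be carried by a sparse set of fields of large 3-rank. The number of surjections onto $\F_3[T]/(T^2)$ is $O(|\mathrm{Cl}(F)[3]|^2)$. So by H\"older's inequality, it would be enough to know that $|\mathrm{Cl}(F)[3]|^{a}$ is bounded on average for a single $a>2$.

\begin{thebibliography}{99}
\bibitem{BHS} M. Bhargava, J. Hanke and A. Shankar, The mean number of 2-torsion elements in the class groups of $n$-monogenized cubic fields, arXiv:2010.15744.
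\bibitem{BS} M. Bhargava and A. Shankar, Ternary cubic forms having bounded invariants, and the existence of a positive proportion of elliptic curves having rank 0, Ann. of Math. 181 (2015), 587--621.
\bibitem{BST} M. Bhargava, A. Shankar and J. Tsimerman, On the Davenport--Heilbronn theorems and second order terms, Invent. Math. 193 (2013), 439--499.
\bibitem{DW} B. Datskovsky and D. Wright, The adelic zeta function associated to the space of binary cubic forms. II: Local theory, J. Reine Angew. Math. 367 (1986), 27--75.
\bibitem{EMMV} M. Einsiedler, G. Margulis, A. Mohammadi and A. Venkatesh, Effective equidistribution and property $(\tau)$, J. Amer. Math. Soc. 33 (2020), 223--289.
\bibitem{EJV} J. Ellenberg, S. Jain and A. Venkatesh, Modeling $\lambda$-invariants by $p$-adic random matrices, Comm. Pure Appl. Math. 64 (2011), 1243--1262.
\bibitem{HB} D. R. Heath-Brown, Quadratic class numbers divisible by 3, Funct. Approx. Comment. Math. 37 (2007), 203--211.
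\bibitem{HW} D. Hubbard and L. C. Washington, Kummer generators and lambda invariants, J. Number Theory 130 (2010), 61--81.
\bibitem{JKLW} S. Jha, D. Kundu, H. Laxmi and L. C. Washington, $p$-class groups in the cyclotomic $\Z_p$-extension of imaginary quadratic fields, arXiv:2610.10452.
\bibitem{KMRT} M.-A. Knus, A. Merkurjev, M. Rost and J.-P. Tignol, \emph{The Book of Involutions}, Amer. Math. Soc., 1998.
\bibitem{KrW} J. Kraft and L. C. Washington, Heuristics for class numbers and lambda invariants, Math. Comp. 76 (2007), 1005--1023.
\bibitem{KuW} D. Kundu and L. C. Washington, The first level of $\Z_p$-extensions and compatibility of heuristics, arXiv:2410.06193.
\bibitem{NH} J. Nakagawa and K. Horie, Elliptic curves with no rational points, Proc. Amer. Math. Soc. 104 (1988), 20--24.
\bibitem{NSW} J. Neukirch, A. Schmidt and K. Wingberg, \emph{Cohomology of Number Fields}, 2nd ed., Springer, 2008.
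\bibitem{tame} \emph{Real quadratic fields whose tame kernel has order divisible by a given prime}, preprint, arXiv:2612.43747.
\bibitem{sands} J. Sands, On the non-triviality of the basic Iwasawa $\lambda$-invariant for an infinitude of imaginary quadratic fields, Acta Arith. 65 (1993), 243--248.
\bibitem{washington} L. C. Washington, \emph{Introduction to Cyclotomic Fields}, 2nd ed., Springer, 1997.
\end{thebibliography}
\end{document}
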